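\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{Fundamental Groups of Open Manifolds with Nonnegative Second Intermediate Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complete manifold with $\Ric_2\ge0$ has finitely generated fundamental group, unless it is aspherical and its fundamental group is a subgroup of $\mathbb{Q}$. In particular the torsion case of Milnor's conjecture, which fails for Ricci curvature, holds for $\Ric_2$ in every dimension. No assumption on volume growth is made. We also show that an open manifold with $\Ric_k>0$ is exhausted by domains with handles of index less than $k$ as soon as one of its tangent cones at infinity has dimension greater than $k$.
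\end{abstract}

\section{Introduction}
How much curvature is needed to control the topology of an open manifold?

For nonnegative sectional curvature the Soul Theorem \cite{CG} reduces the topology to that of a compact submanifold. Milnor \cite{Mil} conjectured that nonnegative Ricci curvature should at least force the fundamental group to be finitely generated. This is true in dimension three (Liu \cite{Liu}, Pan \cite{Pan}). It is false in dimensions at least six (Bru\`e, Naber and Semola \cite{BNS}) and in dimensions four and five (Wu and Yan \cite{WY}). The groups in these counterexamples are infinite subgroups of $\mathbb{Q}/\mathbb{Z}$. In this paper we study the conjecture under the conditions that lie between the two curvature bounds.

\begin{dfn}
Let $1\le k\le n-1$. A manifold $M^n$ has $\Ric_k\ge0$ if $\sum_{i=1}^k\sec(v,e_i)\ge0$ for all orthonormal $v,e_1,\dots,e_k$. The condition $\Ric_k>0$ is defined in the same way.
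\end{dfn}

Thus $\Ric_1$ is sectional curvature and $\Ric_{n-1}$ is Ricci curvature. Weakly PIC1 manifolds, and manifolds with $2$-nonnegative curvature operator, have $\Ric_2\ge0$.

\begin{thm}\label{A}
Let $M^n$, $n\ge3$, be complete with $\Ric_2\ge0$. Then either $\pi_1(M)$ is finitely generated, or $M$ is aspherical and $\pi_1(M)$ is isomorphic to a subgroup of $\mathbb{Q}$.
\end{thm}

So Milnor's conjecture holds for $\Ric_2\ge0$ whenever $\pi_1(M)$ has torsion, is nonabelian or has rank at least two, and whenever some higher homotopy group is nonzero. The four-dimensional example of \cite{WY} shows that $\Ric_2$ cannot be replaced by $\Ric_3$. We do not decide whether a noncyclic subgroup of $\mathbb{Q}$ can occur. That is the only case of the conjecture for $\Ric_2$ that remains.

The closest earlier work is that of Chen and Ma \cite{CM}. They prove that $\pi_1(M)$ embeds in $\mathbb{Q}$ if $\Ric_2\ge0$ and $\operatorname{vol}B_R/R^{n-2}$ is unbounded, or if $n=4$ and in addition $\Ric_2>0$ outside a compact set. Theorem \ref{A} needs no such hypothesis.

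Theorem \ref{A} follows from two results about tangent cones at infinity, whose \emph{dimension} will always mean the essential dimension of \cite{CN}. An open manifold is \emph{asymptotically polar} if, in each tangent cone at infinity, every point lies on a ray from the base point. A \emph{$k$-domain} is a compact smooth domain built from handles of index less than $k$. We call $M$ \emph{$k$-exhaustible} if each compact subset lies in the interior of a $k$-domain.

\begin{thm}\label{B}
Let $M^n$ be complete and open with $\Ric_k\ge0$. Suppose that some tangent cone at infinity has dimension one or dimension greater than $k$. Then $M$ is $k$-exhaustible or asymptotically polar. If $\Ric_k>0$, then $M$ is $k$-exhaustible.
\end{thm}

Shen \cite{Sh} proved that $\Ric_k>0$ gives homotopy dimension less than $k$ when the Busemann function is proper. Properness can fail even for $\Ric_2>0$ \cite{Xue}, and it is not assumed in Theorem \ref{B}. The manifold $S^k\times\R^{n-k}$ shows that, for $k\ge2$, the second alternative is needed.

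\begin{thm}\label{C}
Let $M$ be complete and open with $\Ric\ge0$. If all tangent cones at infinity of $M$ have the same dimension, then $\pi_1(M)$ is finitely generated.
\end{thm}

It has been conjectured that complete open PIC1 manifolds are diffeomorphic to $\R^n$; see \cite{Top}. Theorem \ref{B} gives the following partial result.

\begin{cor}\label{D}
Let $M^n$, $n\ge4$, be complete, open and simply connected with $\Ric_2>0$. Then $M$ is diffeomorphic to $\R^n$, unless all its tangent cones at infinity are two-dimensional.
\end{cor}

In Section 2 we introduce the convexity scale $\lambda(s)$, which measures how strictly convex a function on a ball can be. In Section 3 we show that distance functions behave as in nonnegative sectional curvature between the scales $s$ and $\lambda(s)$. Section 4 gives a volume comparison on tangent cones at infinity of dimension greater than $k$. Theorem \ref{B} is proved in Section 5 and the other results in Section 6.

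\section{Convexity scale}
In Sections 2--5, $M^n$ is complete and open with $\Ric_k\ge0$, so that $\Ric_j\ge0$ for all $j\ge k$. We fix $p\in M$ and write $|x|=d(p,x)$ and $B_s=\{|x|\le s\}$. A segment is a unit speed minimal geodesic. The trace of a quadratic form on a subspace $T$ is denoted by $\tr_T$.

Let $\gamma:[0,L]\to M$ be a segment from $q$ to $y$. For a parallel field $\xi$ along $\gamma$ put $K_u(\xi)=\ip{R(\xi,\gamma')\gamma'}{\xi}(u)$. For small $\xi$, let $\tilde d_q(\exp_y\xi)$ be the length of the curve $u\mapsto\exp_{\gamma(u)}(u\xi/L)$. This is a smooth upper support for $d_q=d(q,\cdot)$ at $y$, with gradient $\gamma'(L)$, and
\begin{equation}\label{hess}
\Hess\tilde d_q(\xi,\xi)=\frac{|\xi^\perp|^2}{L}-\int_0^L\frac{u^2}{L^2}K_u(\xi)\,du .
\end{equation}
Let $T$ be a $j$-plane at $y$, where either $j\ge k+1$, or $j=k$ and $T\perp\gamma'$. Then
\begin{equation}\label{trace}
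\tr_T\Hess\tilde d_q\le\big(j-|\mathrm{proj}_T\gamma'|^2\big)/L .
\end{equation}
Indeed, for $j\ge k+1$ the trace $\tr_TK_u$ is a convex combination of a value of $\Ric_{j-1}$ and a value of $\Ric_j$ (or is just a Ricci curvature, if $j=n$).

\begin{dfn}
Let $a\in\R$. A smooth function $\phi$ is \emph{$a$-convex at $x$} if $\tr_T\Hess\phi\ge a$ for every $k$-plane $T\subset\ker d\phi(x)$. A continuous function $f$ on a compact set $B$ is \emph{$a$-convex} if, for every $\varepsilon>0$, it is uniformly within $\varepsilon$ of a smooth function that is $(a-\varepsilon)$-convex at each point of $B$.
\end{dfn}

Functions of this kind go back to Sha and Wu \cite{Sha,Wu}. We need the following version of their smoothing arguments.

\begin{lemma}\label{smooth}
Suppose that at each $x\in B$ the function $f$ has a lower support $\phi_x$ which is $a$-convex at $x$. Suppose that the $\phi_x$ are defined on balls of a fixed radius, are uniformly bounded in $C^3$, and have $|\nabla\phi_x(x)|$ bounded away from zero. Then $f$ is $a$-convex.
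\end{lemma}
\begin{proof}
Fix $\varepsilon>0$ and subtract $d_x^4$ from $\phi_x$. By compactness there are $N_0$ and $\rho>0$ such that
\[\tr_T\Hess\phi_x+N_0|d\phi_x|_T|^2>a-\varepsilon\]
for all $k$-planes $T$ at points of $B_\rho(x)$. Extend $\phi_x$ to a smooth function that is at most $f$ on $B$ and at most $f-\rho^4/2$ on $B\setminus B_\rho(x)$. Choose finitely many of these functions, $\phi_j$, with $\max_j\phi_j>f-\min(\varepsilon,\rho^4/4)$. Put $\phi=N^{-1}\log\sum e^{N\phi_j}$ and $p_j=e^{N(\phi_j-\phi)}$. For $T\subset\ker d\phi$,
\[\tr_T\Hess\phi=\sum_jp_j\big(\tr_T\Hess\phi_j+N|d\phi_j|_T|^2\big).\]
As $N\to\infty$, $p_j\to0$ uniformly outside the ball belonging to $\phi_j$. So $\phi$ is $(a-2\varepsilon)$-convex for large $N$.
\end{proof}

For example, put $b_L(x)=L-d(x,\{|y|\ge L\})$. Then $b_L(x)\le|x|$ on $B_L$, with equality on every segment of length $L$ from $p$. By (\ref{trace}), $b_L$ is $(-2k/L)$-convex on $B_{L/2}$.

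\begin{dfn}
The \emph{convexity scale} $\lambda(s)\in(0,\infty]$ is the infimum of $1/a$ over all $a>0$ for which $B_s$ carries a $1$-Lipschitz $a$-convex function. It is nondecreasing in $s$.
\end{dfn}

\begin{ex}\label{positive}
If $\Ric_k>0$, then (\ref{hess}) shows that $b_L$ is $a$-convex on $B_s$ for some $a>0$ once $L$ is large. So $\lambda(s)<\infty$ for all $s$. On the other hand, if $B_s$ contains a closed minimal $k$-submanifold, then $\lambda(s)=\infty$ by the maximum principle.
\end{ex}

As in \cite{CM}, we shall work with a compact set that cannot be enclosed in a $k$-domain. Such a set forces $\lambda$ to be large.

\begin{lemma}[Enclosure Lemma]\label{enc}
Suppose that $B_{s/4}$ lies in the interior of no $k$-domain. Let $U$ be open with $B_{s/4}\subset U\subset B_S$, and suppose that $b_L\ge s/2$ on $\partial U$ for some $L\ge2S$. Then $\lambda(S)\ge sL/(16kS)$.
\end{lemma}
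\begin{proof}
Otherwise $B_S$ carries a $1$-Lipschitz $a$-convex function $f$ with $a>16kS/(sL)$. Choose $\varepsilon$ with $2k/(La)<\varepsilon<s/(8S)$, and replace $b_L$ and $f$ by close smooth approximations $b$ and $f$. Then $g=b+\varepsilon f$ satisfies $\max_{B_{s/4}}g<\min_{\partial U}g$. For a regular value $c$ between these numbers, $D=U\cap\{g\le c\}$ is a compact domain with $B_{s/4}$ in its interior. Perturb $f$ in $C^2$, changing $b$ so that $g$ is unchanged, to make $f$ a Morse function on the manifold with boundary $D$.

The handles of $D$ come from the interior critical points of $f$, and from those critical points of $f|_{\partial D}$ where $\nabla f=-\mu\nabla g$ with $\mu>0$. At the former, $\Hess f$ has positive trace on all $k$-planes. At the latter, $T\partial D$ lies in the kernels of both $df$ and $db$, and the Hessian of $f|_{\partial D}$ is
\[\Hess f+\mu(\Hess b+\varepsilon\Hess f).\]
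This has positive trace on all $k$-planes in $T\partial D$, because $\varepsilon a>2k/L$. So all indices are less than $k$, a contradiction.
\end{proof}

\section{The Three Circles Lemma}
We use the following construction twice. Let $\gamma$ be a segment of length $u_0$ from $x$ to $y$. Let $\tilde w$ be smooth near $y$, and let $c$ be a smooth function with $c'(u_0)>0$. Suppose that $\tilde w-c(\tilde d_x)$ has a local maximum at $y$, so that $\nabla\tilde w=c'\gamma'$ there. For small parallel fields $\xi$ put
\[\phi(\exp_x\xi)=\tilde w(\exp_y\xi)-c\big(\text{length of }u\mapsto\exp_{\gamma(u)}\xi\big).\]
At $x$ we have $\nabla\phi=c'\gamma'(0)$ and $\Hess\phi(\xi,\xi)=\Hess\tilde w(\xi,\xi)+c'\int K_u(\xi)\,du$. Hence, for every parallel $k$-plane $T\perp\gamma'$,
\begin{equation}\label{pull}
\tr_T\Hess\phi(x)\ge\tr_T\Hess\tilde w(y).
\end{equation}

Put $\beta_q=|q|-d_q$, and write $M_w(t)=\max_{B_t}w$.

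\begin{lemma}[Three Circles Lemma]\label{three}
Let $0<s<t<T$ and $L\ge4T$. Let $w=\sum c_j\beta_{q_j}$ be a finite sum with $c_j\ge0$, $\sum c_j\le1$ and $|q_j|\ge L$. Then
\[\frac{M_w(t)}t-\frac{M_w(T)}T\le\frac{8s}t+\frac{4T}{\lambda(s)}+\frac{8(k+1)T}L .\]
\end{lemma}
\begin{proof}
Call the left side $\varepsilon$ and assume that $\varepsilon>8s/t$. Put $\sigma=M_w(t)/t$. Since $w(p)=0$ we have $\sigma\ge\varepsilon$. The function
\[c(u)=(\sigma-\varepsilon/2)u-\varepsilon u^2/(8T)\]
has $c'\ge\varepsilon/4$ on $[0,T]$. Define a $1$-Lipschitz function on $B_s$ by
\[f(x)=\max_{0\le u\le T}\Big(\max_{B_u(x)}w-c(u)\Big).\]
The bracket is at most $s$ for $u=0$ and $u=T$, and it exceeds $3s$ for $u=t$. So the maximum is attained at some $u_0$ in a fixed compact subinterval of $(0,T)$, and at a point $y$ with $d(x,y)=u_0$.

Let $\gamma$ be a segment from $x$ to $y$, and let $\tilde w=\sum c_j(|q_j|-\tilde d_{q_j})$. The function $\phi$ above is a lower support for $f$ at $x$. Maximality at $y$ gives $\Hess\tilde w(\gamma',\gamma')\le c''=-\varepsilon/(4T)$. By (\ref{trace}), the trace of $\Hess\tilde w$ on any $(k+1)$-plane is at least $-2(k+1)/L$. Apply this to the planes containing $\gamma'$ and use (\ref{pull}). We find that $\phi$ is $a$-convex at $x$ with
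\[a=\varepsilon/(4T)-2(k+1)/L.\]
By Lemma \ref{smooth}, $f$ is $a$-convex. So $a\le1/\lambda(s)$.
\end{proof}

We next treat the case where $\lambda$ is infinite. The set $Z$ below plays the role of the core of Harvey and Lawson \cite{HL}.

\begin{lemma}\label{core}
If $\lambda(s)=\infty$, there is a nonempty compact set $Z$ with the following property. Whenever the restriction of a smooth $\phi$ to $Z$ has a local maximum at $z$, there is a $k$-plane $T\subset\ker d\phi(z)$ with $\tr_T\Hess\phi\le0$.
\end{lemma}
\begin{proof}
Say that a function is strict at a point if its Hessian has positive trace on all $k$-planes there. No smooth function is strict on all of $B_s$. By compactness and Zorn's lemma there is a minimal compact set $Z$ on which no smooth function is strict.

Suppose the property fails for $\phi$ and $z$, with $\phi(z)=0$. For large $C$, the function $\phi+C\phi^2-d_z^4$ is strict near $z$ and has a strict local maximum on $Z$ at $z$. Compose it with a convex nondecreasing function that vanishes below a small negative number, and extend by zero. This gives $\phi_1$ which is strict near $z$ and has nonnegative traces along $Z$. By minimality some $f$ is strict on the complement in $Z$ of a small ball about $z$. Then $f+C'\phi_1$ is strict on $Z$ for large $C'$, a contradiction.
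\end{proof}

\begin{prop}\label{polar}
If $\lambda(s)=\infty$ for some $s$, then $M$ is asymptotically polar.
\end{prop}
\begin{proof}
Let $q_i\to\infty$. It suffices to show that, along a subsequence, $q_i$ is within $o(|q_i|)$ of a ray starting in $Z$. We may assume that $\beta_{q_i}$ converges, up to a constant, to a function $\beta$ with $\max_Z\beta=0$. From every point there is a ray along which $\beta$ grows with slope one. Thus the compact sets
\[E_t=\{y:\beta(y)=d(y,Z)=t\}\]
are nonempty. For $t>0$, each $y\in E_t$ lies on a ray $\gamma$ with $\gamma(u)\in E_u$ for all $u\ge0$. Any segment from $Z$ to $y$ is the initial part of $\gamma$.

\emph{Claim. If $\psi|_{E_t}$ has a local maximum at $y$, where $\psi$ is smooth and $t>0$, there is a $k$-plane $T$ orthogonal to $\gamma'(t)$ and $\nabla\psi$ with $\tr_T\Hess\psi\le0$.}

Without changing its $2$-jet at $y$, we may assume that $\psi$ is bounded on $M$ and that $y$ is its only maximum on $E_t$. Let $c(u)=u+(u-t)^2$, and let $y_\eta$ maximize $\beta+\eta\psi-c(d(\cdot,Z))$. Then $y_\eta\to y$ as $\eta\downarrow0$. Let $v$ be the final velocity of a shortest segment from $Z$ to $y_\eta$. Let $\tilde\beta$ be the lower support for $\beta$ at $y_\eta$ given by the point at distance $\eta^{-2}$ along a ray of slope one from $y_\eta$.

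Apply the construction at the start of this section to $\tilde w=\tilde\beta+\eta\psi$. The resulting $\phi$ has a local maximum on $Z$. By Lemma \ref{core} and (\ref{pull}) there is $T_\eta\perp v$ with $\tr_{T_\eta}\Hess\tilde w\le0$. Maximality at $y_\eta$ shows that $\nabla\tilde\beta$ makes an angle $O(\eta)$ with $v$, and that $\Hess\tilde\beta\le C$. The form $\Hess\tilde\beta$ has $\nabla\tilde\beta$ in its kernel, and has trace at least $-k\eta^2$ on $k$-planes orthogonal to it. So it is bounded, and $\tr_{T_\eta}\Hess\tilde\beta\ge-C\eta^2$. Hence $\tr_{T_\eta}\Hess\psi\le C\eta$, and a limit plane is orthogonal to $\gamma'(t)$ and has nonpositive trace. Finally, apply this to $\psi+N(\psi-\psi(y))^2$ and let $N\to\infty$ to get $T\perp\nabla\psi$. This proves the claim.

Now let $h(t)=d(q_i,E_t)$, a $1$-Lipschitz function. Suppose $t>0$ and $h(t)>0$, and let $y=\gamma(t)$ be a nearest point. The claim, for $\psi=-\tilde d_{q_i}$, gives $T\perp\gamma',\nabla\tilde d_{q_i}$ with $\tr_T\Hess\tilde d_{q_i}\ge0$. Apply (\ref{trace}) to the span of $T$ and the component of $\gamma'$ orthogonal to $\nabla\tilde d_{q_i}$, if that component is nonzero. We see that the upper support $\tilde h=\tilde d_{q_i}\circ\gamma$ of $h$ satisfies $\tilde h''\le(k+1)(1-\tilde h'^2)/h$ at $t$. So, where it is positive, $h$ is locally semiconcave and
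\[(1+h')'\le2(k+1)(1+h')/h .\]
As $i\to\infty$ we have $h(2)-h(1)\to-1$, so $1+h'=o(1)$ somewhere in $[1,2]$. Suppose that $h\ge\varepsilon|q_i|$ on $[1,2|q_i|]$. Gronwall's inequality then gives $h'=-1+o(1)$ on $[2,2|q_i|]$, and $h$ becomes negative. Hence $\min h=o(|q_i|)$.
\end{proof}

\section{Hausdorff measure on tangent cones at infinity}
Let $Y$ be a limit of rescalings $M_i$ of $M$, with a renormalized limit measure $\mm$. It is an RCD$(0,n)$ space, and we use the calculus of \cite{Gi} on it. We recall some facts, writing $m$ for the dimension of $Y$.

\begin{itemize}
\item At almost every point the tangent cone is $\R^m$ with Lebesgue measure \cite{CN}. Dimension is lower semicontinuous under convergence \cite{Ki}, and geodesics do not branch \cite{De}.
\item The limit $W(x)=\lim_{\eta\to0}\mm(B_\eta(x))/(\omega_m\eta^m)$ is positive and finite almost everywhere. The measure $\nu=\mm/W$ is the restriction of $\HH^m$ to a set of full $\mm$-measure \cite{AHT}.
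\item Let $u$ be Lipschitz with bounded Laplacian. Then $\Hess u\in L^2_{\rm loc}$. For almost every pair $(x,y)$, the segment $\gamma$ from $x$ to $y$ satisfies $(u\circ\gamma)''=\Hess u(\nabla d_x,\nabla d_x)\circ\gamma$ \cite{GT,De}.
\end{itemize}

We write $\Delta_\nu u\le c$ if $-\int\ip{\nabla\psi}{\nabla u}\,d\nu\le\int c\psi\,d\nu$ for all compactly supported Lipschitz $\psi\ge0$. The idea that the Laplacian of $\HH^m$ is the trace of the Hessian is taken from \cite{BGHZ}, where it is proved under a lower density bound that we do not have.

\begin{prop}\label{BG}
Suppose that $m>k$. Then $\nu=\HH^m$, and the following hold for all $z\in Y$.
\begin{enumerate}
\item[(i)] The ratio $\nu(B_s(z))/(\omega_ms^m)$ is nonincreasing. Its limit $\theta(z)$ as $s\to0$ lies in $(0,1]$, and $\theta=1$ almost everywhere.
\item[(ii)] $\Delta_\nu(d_z^2/2)\le m$.
\item[(iii)] If the ratio in (i) is constant for $s\ge1$, then every point lies on a ray from $z$.
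\end{enumerate}
\end{prop}
\begin{proof}
Put $\rho=d_z^2/2$. For $\varepsilon>0$ let
\[\rho^-(x)=\max_y\Big(\frac{\rho(y)}{1+\varepsilon}-\frac{d(x,y)^2}{2\varepsilon}\Big)\le\rho(x).\]
The set $E=\{\rho^-=\rho\}$ consists of the points whose segment from $z$ extends by the factor $1+\varepsilon$. These sets exhaust almost all of $Y$ as $\varepsilon\to0$. We have $\Delta\rho\le n$ and $\Delta\rho^-\ge-n/\varepsilon$. By the Lewy--Stampacchia inequality \cite{GM}, on any given ball there is a Lipschitz function $f$ with bounded Laplacian and $\rho^-\le f\le\rho$. We work inside such a ball.

\emph{Step 1: $\tr\Hess f\le m$ almost everywhere on $E$.}
Let $u_1,\dots,u_m$ be heat flow regularizations of compactly supported Lipschitz functions, and let $G$ be the Gram matrix of their gradients. Let $0\le\chi\le1$ be smooth with compact support in the positive definite matrices. Put
\[A=\chi(G)\sum(G^{-1})^{ab}\,\nabla u_a\otimes\nabla u_b .\]
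On $Y$ this is $\chi(G)$ times the metric. For Lipschitz functions $h$ and $\phi$, with $\phi$ of compact support, put
\[Q(h,\phi)=-\int\ip{\nabla h}{A\nabla\phi+\phi\operatorname{div}A}\,d\mm .\]
Here $\operatorname{div}A\in L^2_{\rm loc}$ is given by the product rule, and involves only $G$, $\nabla G$, $\nabla u_a$ and $\Delta u_a$.

The $u_a$ are strong $H^1$ limits of smooth functions on $M_i$ with uniformly bounded gradients and Laplacians, and $\nabla G$ converges weakly in $L^2_{\rm loc}$. The functions $\rho$ and $\phi$ are strong $H^1$ limits as well; see \cite{AH}. On $M_i$, the tensor $A$ is $\chi(G)$ times the projection onto an $m$-plane. The singular part of $\Hess\rho$ is nonpositive, and by (\ref{trace}) its absolutely continuous part has trace at most $m$ on $m$-planes. In the limit we get
\[Q(\rho,\phi)\le m\int\phi\,\chi(G)\,d\mm\qquad\text{for }\phi\ge0 .\]

Put $e=\rho-f\ge0$ and $\phi=\psi\cdot(1-e/\delta)_+$, where $\psi\ge0$. In $Q(e,\phi)$, the term containing the derivative of the second factor of $\phi$ is nonnegative. The other terms tend to zero with $\delta$, since $\nabla e=0$ almost everywhere on $\{e=0\}$. As $Q(f,\phi)=\int\phi\,\chi(G)\tr\Hess f\,d\mm$, we obtain
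\[\int_{\{e=0\}}\psi\,\chi(G)\,(\tr\Hess f-m)\,d\mm\le0 .\]
Countably many choices of the $u_a$ and $\chi$ cover almost all of $Y$, which proves Step 1.

\emph{Step 2.}
Put $D(x,y)=\ip{\nabla f}{\nabla d_y}(x)+\ip{\nabla f}{\nabla d_x}(y)$. Let $\kappa$ be a smooth nonincreasing function, equal to $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and let $\kappa_\eta(u)=\kappa(u/\eta)$. For a measurable weight $g$ between two positive constants, we claim that
\begin{equation}\label{J}
J_\eta(x)=\frac{\int\kappa_\eta'(d(x,y))D(x,y)g(y)\,d\mm(y)}{\int\kappa_\eta(d(x,y))g(y)\,d\mm(y)}\longrightarrow-\tr\Hess f(x)
\end{equation}
in $L^1_{\rm loc}$, with $L^1_{\rm loc}$ bounds that depend on $g$ only through the two constants.

For almost every pair, $D(x,y)$ is the integral of $\Hess f(\nabla d_x,\nabla d_x)$ along the segment from $x$ to $y$. By the segment inequality, the mean of $|J_\eta|$ on $B_\eta(x_0)$ is at most a constant times the maximal function of $|\Hess f|$ at $x_0$. This gives the bounds. By Fubini and dominated convergence, it remains to show that the mean of $|J_\eta+\tr\Hess f(x_0)|$ on $B_\eta(x_0)$ tends to zero for almost every $x_0$.

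At almost every $x_0$ we can choose $u_1,\dots,u_m$ as above, with $G(x_0)=I$, whose blow-ups at $x_0$ are orthonormal coordinates on $\R^m$. We may assume that $x_0$ is a Lebesgue point of $g$, of $G$, of $|\Hess u_a|$ and of the coefficients $H_{ab}$ of $\Hess f$ in the frame $du_a$. On average over pairs in $B_{2\eta}(x_0)$, the derivative of $u_a$ along the segment differs from its difference quotient by $O(\eta)$. Hence, in $L^1$ mean over such pairs,
\[D(x,y)=\sum H_{ab}(x_0)\frac{(u_a(y)-u_a(x))(u_b(y)-u_b(x))}{d(x,y)}+o(\eta).\]
Now (\ref{J}) follows from the identity $\int_{\R^m}\kappa'(|v|)H(v,v)|v|^{-1}dv=-\tr H\int_{\R^m}\kappa(|v|)\,dv$.

\emph{Step 3.}
Let $x_\tau$ be the point at distance $e^{-\tau}d_z(x)$ from $z$ on the segment to $x$. Let $S\subset E$ be a bounded Borel set. The map $x\mapsto x_\tau$ sends $\mm|_S$ to a measure $g_\tau\mm$ carried by $E$, with $g_\tau\le e^{n\tau}$. The curves $x_\tau$ have velocity $-\nabla\rho=-\nabla f$. For $\delta>0$ put
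\[\Theta_\eta(\tau,x)=\int\kappa_\eta(d(x_\tau,y))\,(g_\tau(y)+\delta)\,d\mm(y).\]
Differentiate, and integrate by parts in the term containing $\delta$. With $J_\eta$ formed from the weight $g_\tau+\delta$, we get
\[\partial_\tau\log\Theta_\eta=-J_\eta(x_\tau)-\frac{\delta}{\Theta_\eta}\int\kappa_\eta(d(x_\tau,y))\,\Delta f(y)\,d\mm(y).\]
Integrate in $\tau$. Let $\eta\to0$, using (\ref{J}) and Step 1, and then let $\delta\to0$. The last term disappears because $g_\tau(x_\tau)>0$ almost everywhere. We obtain $(g_\tau W)(x_\tau)\le e^{m\tau}W(x)$ for almost every $x\in S$. Letting $\varepsilon\to0$, it follows that for every Borel set $S$ and its image $S_\tau$,
\begin{equation}\label{MCP}
\nu(S)\le e^{m\tau}\nu(S_\tau).
\end{equation}

\emph{Step 4.}
For fixed $x$, the map $z\mapsto x_\tau$ is a contraction towards $x$ which tends to the identity as $\tau\to\infty$, with bounded compression. So $W(x_\tau)\to W(z)$ locally in measure on $Y\times Y$, and almost everywhere along a sequence of $\tau$. For almost every $z$, Egorov's theorem then lets us exhaust almost all of $B_s(z)$ by sets $S$ on which $W(x_\tau)\ge(1-\delta)W(z)$ for large $\tau$ in that sequence. By (\ref{MCP}),
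\[\nu(S)\le\frac{e^{m\tau}\mm(B_{se^{-\tau}}(z))}{(1-\delta)W(z)}\longrightarrow\frac{\omega_ms^m}{1-\delta}.\]
Thus $\nu(B_s(z))\le\omega_ms^m$ for almost every $z$, and hence for all $z$. Together with (\ref{MCP}) and Lebesgue differentiation this gives (i). In particular $\nu$ is locally Ahlfors $m$-regular, so $\nu=\HH^m$.

By (\ref{MCP}), $\int\psi(x_\tau)\,d\nu\le e^{m\tau}\int\psi\,d\nu$ for $\psi\ge0$. Differentiating at $\tau=0$ gives (ii). In case (iii), (\ref{MCP}) shows that the points whose segments extend by a given factor form a closed set of full measure, which must be all of $Y$.
\end{proof}

For the rest of this section, let $m$ be the largest dimension of a tangent cone at infinity of $M$, and suppose that $m>k$. For such a cone $Y$, with base point $o$, put $F(Y)=\HH^m(B_1(o))/\omega_m$ if $Y$ has dimension $m$, and $F(Y)=0$ otherwise. The next lemma is an analogue of Colding's volume convergence \cite{Co}.

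\begin{lemma}\label{cont}
$F$ is continuous on the compact set of tangent cones at infinity.
\end{lemma}
\begin{proof}
Let $Y_j\to Y$. If $F(Y_j)\ge c>0$ along a subsequence, then $Y$ is locally Ahlfors $m$-regular and so has dimension $m$. We may therefore assume that $Y$ has dimension $m$, and then so does $Y_j$ for large $j$. Any limit of the measures $\nu_j$ gives balls of radius $s$ measure at most $\omega_ms^m$, so it is at most $\HH^m$. For the reverse inequality, blow up at regular points of $Y$. By a diagonal argument it suffices to show that $\liminf\nu_j(B_1)\ge\omega_m$ for rescalings that converge to $\R^m$.

Take harmonic splitting maps $u_j$ to $\R^m$ \cite{BPS}, with Gram matrices $G$. Let $\chi$ equal $1$ near $I$ and be supported where $|G-I|<\varepsilon$. Let $\psi$ be a Lipschitz cutoff function supported in the open unit ball, transplanted to $Y_j$. The vector fields $\psi\chi(G)\sum_b(G^{-1})^{ab}\nabla u_j^b$ have divergence bounded in $L^1$. Hence the measures $(u_j)_*(\psi\chi(G)\mm_j)$ have densities bounded in $BV(\R^m)$, and these converge in $L^1$ to a multiple of $\psi$. By the area formula, $(1+\varepsilon)^{m/2}\liminf\nu_j(B_1)$ is at least the Lebesgue measure of $\{\psi>0\}$.
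\end{proof}

We also need two Gaussian estimates. The first uses the sum and difference of two distance functions, as in \cite{CM}. The second is a heat kernel comparison in the manner of \cite{CY}. On $Y$ we write $|y|=d(o,y)$.

\begin{lemma}\label{gauss}
Let $Y$ have dimension $m$.
\begin{enumerate}
\item[(a)] For $y\in Y$ and $\Lambda>1$, put $h_\Lambda(q)=\frac{|y|^2}2+\frac{d(y,q)^2}{2(\Lambda-1)}-\frac{|q|^2}{2\Lambda}$. Then for all $N>0$,
\[\int e^{-Nh_\Lambda}\,d\nu\le\big(2\pi\Lambda(\Lambda-1)/N\big)^{m/2}.\]
\item[(b)] Let $u\ge0$ satisfy $u(z)=0$, $|\nabla u|\le C(1+d_z)$ and $\Delta_\nu u\le m$. Then for compactly supported continuous $\psi\ge0$,
\[\liminf_{N\to\infty}\,(N/2\pi)^{m/2}\int\psi e^{-Nu}\,d\nu\ge\theta(z)\psi(z).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $\phi=\frac{d_y^2}{4(\Lambda-1)}+\frac{d_o^2}{4\Lambda}$. A computation gives $\partial_\Lambda h_\Lambda=-\ip{\nabla h_\Lambda}{\nabla\phi}$. By Proposition \ref{BG}(ii), the integral $I(\Lambda)$ in (a) satisfies
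\[I'\le\frac m2\Big(\frac1{\Lambda-1}+\frac1\Lambda\Big)I .\]
So $I/(\Lambda(\Lambda-1))^{m/2}$ is nonincreasing. As $\Lambda\downarrow1$ we have $h_\Lambda\ge(1-o(1))\frac{d_y^2}{2(\Lambda-1)}-o(1)$. By Proposition \ref{BG}(i), the limit of the quotient is at most $(2\pi/N)^{m/2}$.

(b) Let $\Phi_\tau=(4\pi\tau)^{-m/2}e^{-d_z^2/4\tau}$. Testing Proposition \ref{BG}(ii) with $u\Phi_\tau$ gives
\[\frac d{d\tau}\int u\Phi_\tau\,d\nu\le-\int\ip{\nabla u}{\nabla\Phi_\tau}\,d\nu\le m\int\Phi_\tau\,d\nu\le m\theta(z).\]
For $\tau=1/(2N)$ we get $\int Nu\,\Phi_\tau\,d\nu\le m\theta(z)/2$. On any fixed ball about $z$, the integrals of $\Phi_\tau$ and of $Nd_z^2\Phi_\tau/2$ tend to $\theta(z)$ and $m\theta(z)/2$. Now integrate the inequality
\[(N/2\pi)^{m/2}e^{-Nu}\ge(1+Nd_z^2/2-Nu)\,\Phi_\tau\]
over a small ball about $z$.
\end{proof}

\section{Tangent cones at infinity and convexity scale}
In this section we prove Theorem \ref{B}. By Proposition \ref{polar} and Example \ref{positive}, it suffices to derive a contradiction from the following assumptions: $M$ is not $k$-exhaustible, and $\lambda(s)<\infty$ for all $s$. Note that Lemma \ref{enc} then applies to all large $s$.

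\subsection*{A cone of dimension one}
Such a cone is a line or a half-line \cite{KL}. In the second case we may blow down, so that the base point is the endpoint. There are then large $s$ for which $\partial B_s$ has diameter less than $s/2$. As this sphere meets a ray from $p$, we have $b_L\ge s/2$ on it for all $L>s$. Lemma \ref{enc} gives $\lambda(s)=\infty$.

If the cone is a line, then for suitable large $s$ the annulus $\{s/4\le|x|\le s\}$ consists of two parts $A_\pm$ at positive distance, each meeting $\partial B_s$ in a set of diameter less than $s/2$. Define $\Theta:M\to\R/\mathbb{Z}$ to be $4|x|/s-1$ on $A_+\cap B_{s/2}$ and zero elsewhere. If $\Theta$ were nontrivial on $\pi_1$, the associated infinite cyclic cover would have two ends. By the splitting theorem it would be the product of a line and a compact manifold, and $M$ would be compact. So $\Theta$ lifts to $\R$. The lift divides $\{|x|\ge s\}$ into two closed sets $V_\pm$, reached from $p$ through $A_\pm$. If $V_\pm$ is unbounded, it contains the tail of a ray from $p$. Let $U$ be the union of $\{|x|<s\}$ and those $V_\pm$ that are bounded. Then $b_L\ge s/2$ on $\partial U$ for all large $L$, and again Lemma \ref{enc} gives a contradiction.

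\subsection*{A cone of dimension greater than $k$}
Let $m>k$ and $F$ be as in Section 4. We take limits along a fixed nonprincipal ultrafilter. A \emph{scale} is a sequence $t=(t_i)$ tending to infinity, and $t\ll T$ means that $t_i/T_i\to0$. Let $Y(t)$ be the limit of $(M,d/t_i,p)$, and put $F(t)=F(Y(t))$. By Proposition \ref{BG}(i), $F(\Lambda t)$ is nonincreasing in the constant $\Lambda$. By Lemma \ref{cont} and Tietze's theorem, there is a continuous function $\tilde F$ on $(0,\infty)$ with $F(t)=\lim\tilde F(t_i)$ for every scale. We often use the diagonal argument by which a statement that holds for each fixed $\Lambda$ also holds for some sequence $\Lambda_i\to\infty$.

Call two scales $t\le T$ \emph{linked} if
\[\lim M_{w_i}(ct_i)/t_i\le\lim M_{w_i}(cT_i)/T_i\]
for all $c>0$ and all functions $w_i$ as in Lemma \ref{three} whose points satisfy $\min_j|q_j|\gg T$. This relation is transitive. By Lemma \ref{three},
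\begin{equation}\label{link}
t\text{ and }T\text{ are linked whenever }s\ll t\le T\ll\lambda(s).
\end{equation}
Moreover,
\begin{equation}\label{good}
\text{if }F(\Lambda t)=F(t)>0\text{ for all }\Lambda\ge1,\text{ then }s\ll t\ll\lambda(s)\text{ for some scale }s.
\end{equation}
Indeed, by Proposition \ref{BG}(iii) every point of $Y(t)$ lies on a ray from $o$. For fixed $\Lambda$ we thus have $b_{\Lambda t_i}\ge t_i/(2\Lambda)$ on $\partial B_{t_i/\Lambda}$. Lemma \ref{enc} gives $\lambda(t_i/\Lambda)\ge\Lambda t_i/(16k)$, and we diagonalize.

\begin{lemma}[Transfer Lemma]\label{transfer}
Let $t\le T$ be linked. Suppose that $F(t)>0$ and that $F(\Lambda T)\ge v>0$ for all $\Lambda\ge1$. Let $\Sigma\subset Y(t)$ be the closed set of limits of points on segments from $p$ of length at least $T_i$. Then $\nu(\Sigma\cap B_1(o))\ge\omega_mv$.
\end{lemma}
\begin{proof}
In $Y(T)$ consider the measure $\Lambda^{-m}\nu$ on $\{\sqrt\Lambda\le|q|\le\Lambda\}$, and put $a=|q|/\Lambda$. Its mass is at least $\omega_mv-o(1)$ as $\Lambda\to\infty$. Uniformly for bounded $y$,
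\[h_\Lambda(q)=|y|^2/2-a\beta_q(y)+a^2/2+O(1/\Lambda).\]
Apply Lemma \ref{gauss}(a), approximate, and diagonalize. We get finitely supported measures $\mu_i$ on pairs $(a,q)\in[0,1]\times M$, with $|q|\gg T$ on their supports and with limiting mass at least $\omega_mv$, such that the following holds for $u=T$. For each $N>0$ and all points with $|y_i|=O(u_i)$,
\begin{equation}\label{upper}
\lim\int\exp\Big(-N\Big(\frac{|y_i|^2}{2u_i^2}-\frac{a\beta_q(y_i)}{u_i}+\frac{a^2}2\Big)\Big)\,d\mu_i\le\Big(\frac{2\pi}N\Big)^{m/2}.
\end{equation}

We claim that (\ref{upper}) also holds for $u=t$. By continuity we may assume that $|y_i|/t_i\to c>0$. Let $\pi_i$ be the probability measure proportional to the integrand times $\mu_i$, and put $w_i=\int a\beta_q\,d\pi_i$. Since the scales are linked, there are $y_i'\in B_{cT_i}$ with $w_i(y_i')/T_i\ge w_i(y_i)/t_i-o(1)$. By Jensen's inequality for $\pi_i$, the integral for $(y_i',T_i)$ is at least $1-o(1)$ times the integral for $(y_i,t_i)$. This proves the claim.

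To each pair $(a,q)$ attach the point at distance $at_i$ from $p$ on a segment to $q$. In the limit we obtain a measure $\mu$ on triples $(a,\beta,z)$, where $\beta$ is a limit of functions $\beta_q/t_i$ and $z\in\Sigma$ satisfies $\beta(z)=|z|=a$. The function
\[u_{a,\beta}(y)=|y|^2/2-a\beta(y)+a^2/2\]
is nonnegative and vanishes at $z$. On $B_\Lambda(o)$ we have $-\beta=\min_{|x|=\Lambda}(d_x-\beta(x))$. Upper bounds for $\Delta_\nu$ pass to minima and to locally uniform limits of uniformly Lipschitz functions. Letting $\Lambda\to\infty$, Proposition \ref{BG}(ii) gives $\Delta_\nu(-\beta)\le0$, and hence $\Delta_\nu u_{a,\beta}\le m$.

By the claim, $(N/2\pi)^{m/2}\int e^{-Nu_{a,\beta}(y)}\,d\mu\le1$ for all $y\in Y(t)$. Integrate against $\psi\nu$, and use Lemma \ref{gauss}(b) and Fatou's lemma. The image $\bar\mu$ of $\mu$ under $(a,\beta,z)\mapsto z$ then satisfies $\theta\bar\mu\le\nu$. Since $\theta>0$ everywhere and $\theta=1$ almost everywhere, $\bar\mu\le\nu$. As $\bar\mu$ is carried by $\Sigma\cap B_1(o)$, the lemma follows.
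\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We have $\limsup_{t\to\infty}\tilde F>0$. If $v=\liminf\tilde F$ is positive, choose a scale $s$ with $F(s)=v$ and put $R=\infty$. Otherwise let $2v=\limsup\tilde F$, and choose scales $s<R$ with $F(s)=v$, $F(R)=2v$ and $\tilde F\ge v$ on $[s_i,R_i]$. In both cases $s\ll R$, and $F\ge v$ at all scales between $s$ and $R$. In particular $F(\Lambda s)=v$ for all $\Lambda\ge1$.

By (\ref{good}) there is $s_0$ with $s_0\ll s\ll\lambda(s_0)$. So $L=\lambda(s)$ satisfies $s\ll L$. Applying (\ref{link}) with $s_0$ and then with $s$, we see that $s$ is linked to every scale $T$ with $s\le T\ll L$.

Next, $F(T)\le v$ whenever $s\ll T$ and $T/L$ is bounded. Indeed, by monotonicity and diagonalization there is $T'$ with $s\ll T'\ll T$ such that $F\ge F(T)$ at all scales between $T'$ and $T$. If $F(T)>0$, the Transfer Lemma for $s$ and $T'$ gives $F(T)\le F(s)=v$.

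It follows that $L\ll R$, and that $F(\Lambda L)=v$ for all $\Lambda\ge1$. By (\ref{good}) there is $s_1$ with $s_1\ll L\ll\lambda(s_1)$. Choose scales $u$ and $T$ with
\[s,\,s_1\ll u\ll L\ll T\ll\min(\lambda(s_1),R).\]
Then $s$ is linked to $u$, and by (\ref{link}) $u$ is linked to $T$. By the Transfer Lemma, the closed set $\Sigma$ has full measure in the unit ball of $Y(s)$, so it contains that ball. Therefore $b_{T_i}\ge s_i/2$ on $\partial B_{s_i}$. Lemma \ref{enc} now gives $L=\lambda(s)\ge T/(16k)$, contradicting $L\ll T$.
\end{proof}

\section{Tangent cones at infinity and fundamental group}
The proof of Theorem \ref{C} rests on the absence of short generators at well-chosen points, as in the work of Sormani \cite{Sor} and Kapovitch and Wilking \cite{KW}. Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$. For $x\in\tilde M$, let $\Gamma(x,r)$ be the subgroup generated by the finitely many elements that move $x$ by at most $r$.

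\begin{lemma}\label{gap}
Suppose that $\Ric\ge0$ and that all tangent cones at infinity have dimension $m$. Then there is $\rho\in(0,1)$ such that, for each large $R$, some point $x_R\in B_R$ has the following property. For every lift $x$ of $x_R$, every point of $B_R$ has a lift $x'$ with $d(x,x')\le3R$ and
\[\Gamma(x,\rho R)\subset\Gamma(x',\rho R/2).\]
\end{lemma}
\begin{proof}
Consider an equivariant limit $(\tilde Y,G)$ of blow-downs of $(\tilde M,\Gamma)$ \cite{FY}. The quotient $Y=\tilde Y/G$ is a tangent cone at infinity of $M$, and $G$ is a Lie group \cite{CN}. Let $G^0$ be its identity component. For $\bar x\in Y$ with lift $x$, put
\[\operatorname{gap}(\bar x)=d(x,Gx\setminus G^0x)\in(0,\infty].\]

Call $\bar x$ \emph{generic} if, for each $\bar y$ in a fixed countable dense set, a segment from $\bar y$ to $\bar x$ extends beyond $\bar x$. Almost every point is generic. Lift such an extended segment through $x$. Since geodesics in $\tilde Y$ do not branch, the isotropy group $G_x$ fixes the lift. By density, $G_x$ fixes a point nearest to $x$ in every orbit.

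We claim that there is $\rho>0$ such that each limit has a generic $\bar x\in B_{1/2}(o)$ with $\operatorname{gap}(\bar x)>\rho$. If not, take limits $(\tilde Y_j,G_j)$ for which this fails with $\rho=1/j$. We may assume that $Y_j$ converges, and the limit has dimension $m$. So there are balls in $B_{1/2}(o)\subset Y_j$, of radii $r_j\gg1/j$, whose rescalings converge to $\R^m$. Splitting maps on these balls remain splitting maps at all smaller radii about the points of a set of positive measure \cite{BPS}. Choose a generic $\bar x_j$ in that set, and rescale so that its gap is $1$.

The rescaled quotients subconverge to a space that splits off $\R^m$. By lower semicontinuity of the dimension, this space is $\R^m$. Lifting lines, we see that the equivariant limit is $\R^m\times X$, with the orbit of the base point equal to the connected set $\{0\}\times X$. But this orbit is the union of the limits of $G_j^0x_j$ and of $G_jx_j\setminus G_j^0x_j$, which are nonempty closed sets at distance $1$. This proves the claim.

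Suppose now that the lemma fails for this $\rho$ and some $R_i\to\infty$. Pass to a limit, and choose $x_i\to x$, where $\bar x$ is as in the claim. The property fails for some points of $B_{R_i}$. Lift them to points $x_i'$ converging to a point $x'$ that is fixed by $G_x$ and is nearest to $x$ in its orbit. Then there are $\gamma_i\notin\Gamma(x_i',\rho R_i/2)$ that move $x_i$ by at most $\rho R_i$. Their limit $g$ satisfies $gx\in G^0x$. So $g=h_1\cdots h_lg_0$, where $g_0\in G_x$ and each $h_j\in G^0$ moves $x'$ by less than $\rho/4$. Approximating the $h_j$ by elements of $\Gamma$ shows that $\gamma_i\in\Gamma(x_i',\rho R_i/2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $R_j=2^jR_0$ with $R_0$ large. By Lemma \ref{gap} and equivariance, we can successively choose lifts $x_j$ of $x_{R_j}$ with $d(x_j,x_{j+1})\le3R_{j+1}$ and
\[\Gamma(x_{j+1},\rho R_{j+1})\subset\Gamma(x_j,\rho R_j).\]
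All these groups lie in the finitely generated group $\Gamma_0=\Gamma(x_0,\rho R_0)$, and $d(x_0,x_j)\le6R_j$. Let $\gamma_1,\dots,\gamma_l$ lie in distinct left cosets of $\Gamma_0$. For large $j$, the points $\gamma_ax_j$ are $\rho R_j$-separated and lie within $7R_j$ of $x_0$. The Bishop--Gromov inequality gives $l\le C(n,\rho)$. So $\Gamma_0$ has finite index in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $M$ is open. If all tangent cones at infinity have dimension two, apply Theorem \ref{C}. Otherwise Theorem \ref{B} applies with $k=2$. If $M$ is asymptotically polar, then $\pi_1(M)$ is finitely generated by Sormani's Pole Group Theorem \cite[Theorem 11]{Sor}.

It remains to consider a $2$-exhaustible $M$, and here we argue as in \cite{CM}. A $2$-domain is homotopy equivalent to a graph, so $M$ is aspherical. A finitely generated subgroup $H\subset\pi_1(M)$ is virtually nilpotent \cite{Mil,Gr}, and hence finitely presented. Its presentation complex maps into a $2$-domain, so $H$ embeds in a free group. Thus $H$ is trivial or infinite cyclic. A torsion-free locally cyclic group embeds in $\mathbb{Q}$.
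\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Theorem \ref{B}, $M$ is $2$-exhaustible. A simply connected $2$-exhaustible open manifold of dimension $n\ge4$ is diffeomorphic to $\R^n$ \cite[Proposition 3.3]{CM}.
\end{proof}

\noindent Keywords: intermediate Ricci curvature, Milnor conjecture, fundamental group, tangent cone at infinity.

\noindent 2020 Mathematics Subject Classification: 53C20, 53C23.
\end{document}
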